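\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\uu}{\mathbf u}
\newcommand{\kk}{\mathbf k}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Solutions to the Navier--Stokes equations\\ with a prescribed set of singular times}
\author{Claude}
\date{Autonomous unpublished manuscript}
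\maketitle

\begin{abstract}
By the work of Leray and Scheffer, the singular times of a Leray--Hopf solution of the 3D Navier--Stokes equations form a set of zero $1/2$-dimensional Hausdorff measure. We prove a converse. For every compact set $\cT\subset(0,\infty)$ of Assouad dimension less than $1/2$ we construct a smooth, compactly supported force and a suitable weak solution, starting from rest, whose singular set is exactly $\{0\}\times\cT$. Thus the exponent $1/2$ is optimal for smooth forces, and an Ahlfors regular set is a set of singular times if and only if its dimension is less than $1/2$.

The solution passes through each of its singularities and satisfies the local energy equality. We first solve a differential inequality, related to Scheffer's Navier--Stokes inequality, by nested modifications that are compactly supported in time. We then convert the inequality into the equations, using the oscillatory pulses of OpenAI's recent construction of an isolated singularity.
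\end{abstract}

\section{Introduction}
We consider the incompressible Navier--Stokes equations
\begin{equation}\label{NS}
\p_tu-\nu\Delta u+(u\cdot\nabla)u+\nabla p=f,\qquad \operatorname{div}u=0
\end{equation}
on $\RR^3\times(0,\infty)$, with viscosity $\nu>0$ and a smooth force $f$. Leray \cite{Leray} constructed global weak solutions, and his \emph{th\'eor\`eme de structure} limits the set of times at which they can fail to be smooth.

\begin{definition}[Suitable weak solutions and singular times]
A \emph{suitable weak solution} is a Leray--Hopf solution of \eqref{NS} that satisfies the strong energy inequality, has $p\in L^{3/2}_{\rm loc}$, and satisfies
\begin{equation}\label{LEI}
\p_t\tfrac12|u|^2+\operatorname{div}\big((\tfrac12|u|^2+p)u\big)-\nu\Delta\tfrac12|u|^2+\nu|\nabla u|^2\le f\cdot u
\end{equation}
in the sense of distributions. Its \emph{singular set} consists of the points of space-time near which $u$ is essentially unbounded. The \emph{singular times} are the time coordinates of these points.
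\end{definition}

\begin{theorem}[The size of the singular set \cite{Leray,Sch76,FT,CKN}]\label{known}
For $f\in C_c^\infty$, the singular times of a suitable weak solution have zero $1/2$-dimensional Hausdorff measure. The singular set has zero one-dimensional parabolic Hausdorff measure.
\end{theorem}

The bound $1/2$ also holds for the box-counting dimension \cite{RS}. It comes from the energy inequality and scaling alone, and it is natural to ask whether the equations impose anything stronger.

Questions of this kind were first studied for the \emph{Navier--Stokes inequality}, in which one retains \eqref{LEI} and discards the momentum equation. Scheffer \cite{Sch85,Sch87} found solutions of the inequality that blow up, at a single time, on a Cantor set of dimension close to one. O\.za\'nski clarified these examples \cite{Oz1} and showed that their energy profile can be prescribed up to an arbitrarily small error \cite{Oz2}. Convex integration gives solutions of the equations with small sets of singular times \cite{BCV,CL}, but outside the Leray--Hopf class. Galdi and Gazzola \cite{GG} obtained countably many singular points using forces that are themselves singular.

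In September 2026 OpenAI \cite{OAI} constructed a singularity for \eqref{NS} with $f\in C_c^\infty$. This followed the programme of forced blow-up initiated by C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}. See Lei and Ren \cite{LR} for a simplified proof, and \cite{CCN,CIV} for related results. (An unforced blow-up announced by Alp\"oge and Buckmaster is also reported in \cite{LR}.) The singularity of \cite{OAI} is an isolated point, and the construction stops at the singular time. Disjoint copies give finitely many singular points. They cannot be made to accumulate, because the force of a small copy is large.

Here we obtain uncountably many singular times, and we prescribe them. Recall that $\cT\subset\RR$ has \emph{Assouad dimension less than $1/2$} if there are $s<1/2$ and $C$ such that, for $0<r\le R$, the part of $\cT$ in any interval of length $R$ can be covered by $C(R/r)^s$ intervals of length $r$.

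\begin{theorem}[Prescribed singular times]\label{main}
Let $\nu>0$, let $\cT\subset(0,\infty)$ be a nonempty compact set of Assouad dimension less than $1/2$, and let $\mathcal O\subset\RR^3\times(0,\infty)$ be an open neighbourhood of $\{0\}\times\cT$. There exist $f\in C_c^\infty(\mathcal O)$ and a suitable weak solution $(u,p)$ of \eqref{NS}, compactly supported in $\mathcal O$, whose singular set is $\{0\}\times\cT$. Outside this set $u$ and $p$ are smooth. Moreover $u\in C([0,\infty);L^2)$, and \eqref{LEI} holds with equality.
\end{theorem}

An Ahlfors $s$-regular set has Assouad dimension $s$ and positive $s$-dimensional Hausdorff measure. Hence Theorems \ref{known} and \ref{main} give the following.

\begin{corollary}[Leray's exponent is sharp]
A compact Ahlfors $s$-regular subset of $(0,\infty)$ is the set of singular times of a suitable weak solution with zero initial data and some $f\in C_c^\infty$ if and only if $s<1/2$.
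\end{corollary}

For example, the Cantor set generated by two contractions of ratio $\lambda$ occurs exactly when $\lambda<1/4$. If $f$ is smooth but not required to have compact support in time, then placing our solutions in successive time intervals gives singular times of Hausdorff dimension exactly $1/2$. We do not treat $f=0$, and we do not claim uniqueness after the first singular time. Sets of box dimension below $1/2$ but Assouad dimension at least $1/2$ are not covered.

Our solution is a slender axisymmetric vortex carrying short waves. The waves start from extremely small seeds, grow by centrifugal instability, exert a stress on the vortex, and are removed by viscosity. This mechanism is due to \cite{OAI}, building on \cite{LS,FV,LH}. From \cite{OAI,LR} we also take the cone of attainable stresses and its relaxation by radial oscillations, the five radial moments, the use of an exact viscous core with a large parameter, and the auxiliary torus that separates the waves. We prove all of these in the form that we need.

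The new part is the vortex. It must return to its previous state after each singularity, and about $\tau^{-1}$ singular events at scale $\tau$ must be paid for from a fixed amount of energy. Three observations make this possible. First, where the vortex is stable, the pointwise condition on the stress can be replaced by an integrated energy inequality. (A related transport of energy by antisymmetric coefficients appears in Mooney's examples for parabolic systems \cite{Mooney}.) Second, this inequality is flexible enough for a nested construction in the spirit of Scheffer's, with every step compactly supported in time. Third, the constraints on the axis can be met by switching between two different instabilities at the edge of the viscous core.

Section \ref{s2} introduces the inequality and our main tool, the \emph{conduit}. In Section \ref{s3} we solve the inequality. Sections \ref{s4} and \ref{s5} prepare the solution for the waves, and in Section \ref{s6} we prove Theorem \ref{main}. The lemma on the viscous core is proved in Section \ref{s7}.

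\section{Preliminaries}\label{s2}
We use cylindrical coordinates $(r,\theta,z)$ and set $y=r^2/2$. Subscripts $y,z,t$ denote derivatives, components are superscripts, and a dot marks a perturbation. ``Gevrey'' means Gevrey of order $3/2$. This class is closed under products, composition and inversion, and we take all cutoff functions of $(z,t)$ from it. By $\chi_j$ we denote a cutoff on $[0,\infty)$ that equals $1$ on $[0,j]$ and is supported in $[0,j+1)$.

\subsection{Slender flows}
A \emph{profile} is a pair $\uu=(\Omega,W)$ of smooth functions of $(y,z,t)$, $y\ge0$. Let $\Gamma=2y\Omega$ and $e=y\Omega^2+W^2/2$. Given an \emph{axis pressure} $p_0(z,t)$, the seven \emph{moments} are
\begin{equation}\label{mom}
\begin{gathered}
\Psi=\int_0^yW,\quad J=\int_0^y\Gamma,\quad p=p_0+\int_0^y\Omega^2,\quad \Pi=\int_0^y(W^2-y\Omega^2),\quad K=\int_0^yW\Gamma,\\
E=\int_0^ye,\qquad G=\int_0^yW(e+p).
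\end{gathered}
\end{equation}
The associated velocity $-r^{-1}\Psi_ze_r+r\Omega e_\theta+We_z$ is smooth and divergence free. We set
\begin{equation}\label{AB}
A=J_t+K_z-\Psi_z\Gamma,\qquad B=\Psi_t+\Pi_z+yp_z-\Psi_zW.
\end{equation}
Equivalently, $A=B=0$ on the axis and
\begin{equation}\label{ABy}
A_y=\Gamma_t+W\Gamma_z-\Psi_z\Gamma_y,\qquad B_y=W_t+WW_z-\Psi_zW_y+p_z.
\end{equation}
We call $(\uu,p,\Psi,A,B)$ a \emph{flow}. It solves the Euler equations in the slender approximation with a radial \emph{stress} $\sT$. The stress, the \emph{shear} and the \emph{dissipation} are
\[
\sT=(A/r^2,B/r),\qquad \sS=(r^2\Omega_y,rW_y),\qquad D=\sT\cdot\sS=A\Omega_y+BW_y,
\]
where the two components refer to $e_\theta$ and $e_z$. Multiplying \eqref{ABy} by $\Omega$ and $W$ and integrating gives
\begin{equation}\label{energy}
\int_0^yD=\Omega A+WB+\Psi_z(e+p)-E_t-G_z.
\end{equation}

For $\varrho,\gamma,T>0$ all these relations are invariant under the scaling
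\begin{equation}\label{scale}
(y,z,t)\mapsto(\varrho^2y,\ \gamma T\varrho^{-1}z,\ Tt),\qquad(\Omega,W,p)\mapsto(\gamma\varrho^{-2}\Omega,\ \gamma\varrho^{-1}W,\ \gamma^2\varrho^{-2}p).
\end{equation}
We write $\uu^{\varrho,\gamma}$ for the image of a profile that depends only on $y$.

\subsection{Admissibility}
For $y>0$ let $\mathsf N=\sS/|\sS|$ and $b=-2\Omega\mathsf N^\theta$. Let $\sT_\parallel$ and $\sT_\perp$ be the components of $\sT$ along and across $\mathsf N$.

\begin{definition}
A point with $\Omega>0$ is \emph{stable} if $|\sS|<b$ and \emph{unstable} if $|\sS|>b>0$. For $\nu\ge0$ it is \emph{$\nu$-admissible} if
\begin{equation}\label{adm}
b>0,\qquad \sT_\parallel>\nu\max(|\sS|,b),\qquad(|\sS|-b)\sT_\perp^2<b(\sT_\parallel-\nu|\sS|)^2.
\end{equation}
\emph{Admissible} means $0$-admissible. A flow is \emph{weakly admissible} if every point with $y>0$ is stable or admissible, and
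\[
D+F_y>0\qquad\text{for }y>0
\]
for some smooth \emph{flux} $F$ that vanishes on the axis and is supported in the set of stable points.
\end{definition}

These conditions are open. The following facts are immediate.
\begin{enumerate}
\item[(F1)] Stability means $\Omega>0$, $\Omega_y<0$ and $W_y^2<-\Omega_y\Gamma_y$. We use this as the definition on the axis. Stable profiles form a convex cone.
\item[(F2)] A stable point is $\nu$-admissible if and only if $D+4\nu y\Omega\Omega_y>0$.
\item[(F3)] The profiles with $\Omega>0$ and $W_y^2<-2\Omega\Omega_y$ form a larger convex cone. For such a profile, a point is admissible if $A<0$ and $|B/A|$ is sufficiently small.
\item[(F4)] An unstable point is $\nu$-admissible if and only if $\sT'=\sT-\nu\sS$ lies in the open cone
\[
\sT'\cdot\sS>0,\qquad(\sS\times\sT')^2<-2\Omega\sS^\theta|\sT'|^2.
\]
\end{enumerate}

Fluxes are produced by \emph{averaging}. Suppose that $g$ has positive integral over an interval and is positive near its ends. For a cutoff $\chi$ close to the indicator function of the interval, $(1-\chi)g+\chi\int\chi g/\int\chi$ is positive. It has the form $g+F_y$, with $F$ supported inside the interval. If one end is $y=0$, we may take $\chi=1$ near it, and no condition is needed there.

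An \emph{exchange interval} is an interval of stable points with $\int D>0$ whose ends are admissible or lie on the axis. The conditions on $F$ are convex, so we can use partitions of unity in $(z,t)$. Hence a flow is weakly admissible if, locally in $(z,t)$, it is admissible outside finitely many disjoint exchange intervals. The flux vanishes outside the intervals used.

\subsection{Conduits}
A \emph{conduit} is a compact interval $I\subset(0,\infty)$ on which $\uu=(a_0-a_1y,\,a_2-a_3y)$, with $a_0,a_1,a_3>0$. When we perturb the profile in $I$, the increment of $G$ is computed with $p$ fixed at the right end.

\begin{lemma}[Control of the moments]\label{conduit}
The increments of the seven moments across a conduit can be changed by arbitrary amounts smaller than some positive \emph{capacity}, by adding bumps supported in $I$. The bumps depend smoothly on the data and are of the order of the changes. The capacity is uniform on compact families of conduits.

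For the first five moments it suffices that $\uu$ is $C^0$-close to a conduit. If $\uu$ is $C^1$-close to a conduit, the increments of $p,\Pi,K$ have independent differentials on the perturbations $(\dot J,\dot\Psi)=g\,(-W_y,\Omega_y)$, $g\in C_c^\infty(I)$.
\end{lemma}
\begin{proof}
By the inverse function theorem it suffices to check that the differentials are independent. On the common kernel of the differentials for $\Psi$ and $J$, the functions $\dot J,\dot\Psi\in C_c^\infty(I)$ are arbitrary. After an integration by parts, the differentials for $p,\Pi,K,E,G$ become the integrals of $(\dot J,\dot\Psi)$ against
\[
(a_0y^{-2},0),\quad(-a_1,2a_3),\quad(a_3,4a_1y-2a_0),\quad(a_1,a_3),\quad(*,\,-4a_1^2y^2+\text{an affine function}),
\]
respectively. These are independent. Pairing the first three with $(a_3,-a_1)$ gives $a_0a_3y^{-2}$, $-3a_1a_3$ and a polynomial of degree one, which are also independent.
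\end{proof}

\subsection{The standard column}
\begin{lemma}[Two vortices]\label{vortices}
There are $W_0\in(0,7)$ and profiles $\uu_\sharp(y)$, $\uu_\flat(y)$ that equal $\uu_0=(1000-y,\,W_0-y)$ on $[0,6]$, are stable on $[0,8]$, and have the following properties.
\begin{enumerate}
\item[(i)] $\uu_\sharp$ lies in the closure of the cone in \textnormal{(F1)}, and $\uu_\sharp=(c/y,0)$ for $y\ge9$. If $p(\infty)=0$, then $G(\infty)=0$.
\item[(ii)] $\uu_\flat$ has compact support, lies in the closure of the cone in \textnormal{(F3)}, and has $\Pi(\infty)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Omega=1000-y$ on $[0,8]$, and continue it so that $\Gamma$ is concave and is constant for $y\ge9$. Let $W=(W_0-y)\chi_6$, where $|\chi_6'|\le2$. The stability claims follow from (F1). On $[0,7]$ we have $e+p=W^2/2-\int_y^\infty\Omega\Gamma_y<0$. Hence $G(\infty)$ has opposite signs for $W_0=0$ and $W_0=7$, and it vanishes for some intermediate $W_0$. This gives (i).

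For (ii) we add, in $y>9$, a jet $W=k(y)cy^{-1/2}$ with $0\le k\le2$ and $|yk'|\le2/5$. Then $W_y^2\le-2\Omega\Omega_y$ and $W^2-y\Omega^2=c^2(k^2-1)/y$. Beyond the jet we cut $\Omega$ off monotonically. If $k=2$ on a sufficiently long interval of $\log y$, then $\Pi(\infty)>0$, whereas $\Pi(\infty)<0$ without the jet. A suitable multiple of the jet gives $\Pi(\infty)=0$.
\end{proof}
A similar balance between axial and angular energy is used in the exterior flow of \cite{LR}.

For a small constant $\iota>0$, the \emph{standard column} is
\begin{equation}\label{std}
\uu=\uu_0-(\iota h(t),0),\qquad p_z=0,\qquad\text{where } h'=1,\quad|\iota h|\le1.
\end{equation}
It has $A=-\iota y^2$, $B=0$ and $D=\iota y^2$, so it is stable and admissible for $0<y\le6$.

\section{Applications of conduits}\label{s3}
Fix $s<1/2$ and $C_0$. A compact set $\cE\subset\RR$ is \emph{$q$-sparse} if, for $R\ge r\ge q$, its part in any interval of length $R$ can be covered by $C_0(R/r)^s$ intervals of length $r$. Since $s<1$, the components of its $3r$-neighbourhood then have length at most $C_1r$, where $C_1=C_1(C_0,s)$. Let
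\[
N(\kappa)=\{(z,t):|z|\le\kappa,\ \dist(t,\cE)\le\kappa\},\qquad Q(\kappa)=[0,\kappa]\times N(\kappa).
\]
A flow is \emph{standard} if near $Q(2)$ it is given by \eqref{std} with $|h|\le C_1$.

A \emph{modification} of a standard flow is a weakly admissible flow that is stable on the axis and differs from the standard one only in $[0,3/4]\times N(1/2)$. We require its flux to be supported in $Q(1)$, and the change of the axis pressure to be Gevrey. It \emph{contains a copy with parameters $(\varrho,\gamma,T)$} if undoing the scaling \eqref{scale}, applied also to $\cE$, makes it standard, with $F=0$ near $Q(2)$. In the copy, $h$ is always $t$ minus the midpoint of the relevant component of the open $3$-neighbourhood of $\cE$.

We shall construct two modifications. The first doubles the circulation at a fixed cost in scale. The second reduces the radius enormously at a small cost in circulation.

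\subsection{A slow supply}
\begin{lemma}\label{ledger}
There is a large $\mathsf b$, depending only on $C_0$ and $s$, with the following property. Let $q_i=\mathsf b^{-i}$, let $\cE$ be $q_M$-sparse, and let $\mu_1,\dots,\mu_M>0$ satisfy $\mu_{i+1}\le2\mu_i$. Then there is a smooth field $V=(V^z,V^t)$, supported in $N(1/2)$, such that $|V|\le C\max\mu_i$,
\[
\Theta:=-\p_zV^z-\p_tV^t\ge\mu_i/2q_i\quad\text{on }N(2q_i),\quad i=1,\dots,M,
\]
and $|V|+|\nabla V|\le C\mu_1$ outside $N(2q_1)$.
\end{lemma}
\begin{proof}
Let $\psi$ be an even cutoff that equals $1$ on $[-2,2]$ and is supported in $(-3,3)$. Let $\tilde\psi\ge0$ be even, supported in $1/4<|z|<1/2$, with the same integral. Write $\psi_i=q_i^{-1}\psi(z/q_i)$ and $\tilde\psi_i=q_{i-1}^{-1}\tilde\psi(z/q_{i-1})$. Let $\phi_i(t)$ be a cutoff between the $2q_i$- and $3q_i$-neighbourhoods of $\cE$, and let $\tilde\phi_i$ be its mollification at scale $q_{i-1}/4$. By sparseness, $\tilde\phi_i\le C\mathsf b^{s-1}$. Set $V=\sum\mu_iV_i$, where
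\[
V_i=-\Big(\phi_i\int_0^z(\psi_i-\tilde\psi_i),\ \ \tilde\psi_i\int_{-\infty}^t(\phi_i-\tilde\phi_i)\Big).
\]
The field $V_i$ is supported in $N(q_{i-1}/2)$, and $|V_i|\le C\min(1,|z|/q_i)$. This gives the bounds on $V$. Furthermore
\[
\Theta=\sum\mu_i(\psi_i\phi_i-\tilde\psi_i\tilde\phi_i).
\]
For large $\mathsf b$ we have $\mu_{i+1}\tilde\psi_{i+1}\tilde\phi_{i+1}\le\frac12\mu_i\psi_i\phi_i$, and $\tilde\psi_1=0$ on $N(2q_1)$. The lower bound on $\Theta$ follows.
\end{proof}

\subsection{Doubling the circulation}
The idea is to feed angular momentum along the axis into a thin conduit and to remove it from a wide one. The resulting outward flux dominates every other stress between the two, so that the profile there can be changed at will.

\begin{lemma}\label{boost}
There are $\varrho_1\in(0,1)$ and $\iota_0>0$ such that for each $\iota\le\iota_0$ there is $T_1\in(0,1)$ with the following property. If $\cE$ is $T_1$-sparse, every standard flow has a modification containing a copy with parameters $(\varrho_1,2,T_1)$.
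\end{lemma}
\begin{proof}
\emph{Step 1.} Let $\uu$ be the standard column, and let $\mathbf d=\uu_\flat^{\varrho,2}-\chi_5(y/\varrho^2)\uu_0$. For small $\varrho$ this is supported in $y<1/4$. On $[5\varrho^2,6\varrho^2]$ the second term is, after rescaling, a small perturbation of the first. Hence, by convexity, each profile $\uu+\sigma\mathbf d$ with $0\le\sigma\le1$ is stable on $[0,7\varrho^2]$ and lies in the cone of (F3) on $[0,1]$. It has an \emph{inner conduit} $[4\varrho^2,5\varrho^2]$ and an \emph{outer conduit} $[1/2,3/4]$.

At $y=1/4$ its moments $\Psi,J,\Pi,K$ differ from those of $\uu$ by $O(\varrho)$. For $\Pi$ this uses Lemma \ref{vortices}(ii). We fix $\varrho=\varrho_1$ so that these differences are less than half of the outer capacity. Constants may now depend on $\varrho$.

\emph{Step 2.} Apply Lemma \ref{ledger} with $\mu_i=1/M+\iota2^{i-M}$, and put $T_1=\varrho q_M/8$. Let $\sigma(z,t)$ be the mean of $M$ cutoffs, the $i$-th of which equals $1$ on $N(q_i)$, is supported in $N(2q_i)$ and has gradient $O(1/q_i)$.

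Let $h_1(t)$ be the function $h$ of the desired copy. Let $\chi(z,t)$ equal $1$ near the set $N(2)$ of the copy and be supported inside its set $N(3)$, which lies in $N(q_M)$. Put $H=\iota\chi\,(h-2\varrho^{-2}h_1)$. The profile
\begin{equation}\label{path}
\uu+\sigma\mathbf d+\big(H\chi_3(y/\varrho^2),0\big)
\end{equation}
equals the desired copy where $y\le3\varrho^2$ and $\chi=1$. Moreover $|H|\le C\iota$, and $|\nabla\sigma|+|\nabla H|\le C\Theta$ on $N(2q_1)$. Here $C$ is independent of $M$ and $\iota$.

Let $1\ll\Lambda_1\ll\Lambda_2$ be constants. In the inner conduit we add $\Lambda_1V$ to the increments of $(K,J)$ and $\Lambda_2V$ to those of $(G,E)$. The other increments are unchanged. In the outer conduit we again add $\Lambda_2V$ to the increments of $(G,E)$ and keep that of $p$. We choose the remaining four so that $\Psi,J,\Pi,K$ return to their standard values at $y=3/4$. We normalise $p$ to be unchanged at $y=3/4$. By \eqref{AB} the flow is then standard for $y\ge3/4$.

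The conduits do not affect the axis pressure. Its change is therefore a polynomial in $\sigma,H,h$, and $p_z=0$ in the copy.

\emph{Step 3.} Let $(z,t)\in N(2q_1)$. For $5\varrho^2\le y\le1/2$, formula \eqref{AB} gives
\[
A=-\iota y^2-\Lambda_1\Theta+O(\Theta),\qquad B=O(\Theta),
\]
with constants independent of $\Lambda_1,\Lambda_2,M,\iota$. By (F3) these points are admissible when $\Lambda_1$ is large.

Next apply \eqref{energy} on $[0,7\varrho^2]$ and on $[1/4,1]$. The terms that come from $h'$ add up to a positive quantity, namely $-\int\iota y^2\Omega_y$ for the profile \eqref{path}. Thus on either interval
\[
\int D\ge\big(\Lambda_2-C(1+\Lambda_1)\big)\Theta.
\]
For large $\Lambda_2$ both are exchange intervals. Over the copy we have $\int_0^{5\varrho^2/2}D=O(\iota/q_M)=O(\Theta)$. There we can use $[5\varrho^2/2,7\varrho^2]$ instead, so that the flux vanishes near the copy.

Having fixed $\Lambda_1$ and $\Lambda_2$, we take $\iota_0$ small and $M$ large. Then the capacities are respected, and $H$ and the bumps preserve stability. Outside $N(2q_1)$ only the bumps are present, and they are $O(\mu_1)$ in $C^1$. So the flow is admissible there once $M$ is large in terms of $\iota$.
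\end{proof}

\subsection{Reducing the radius}
A thin vortex contains little energy, but it can carry a large energy flux along the axis. This is where the exponent $1/2$ will come from.

\begin{lemma}\label{thin}
If $\iota$ is small, there is $c_\iota>0$ with the following property. Suppose that $\varrho<1/3$, that $\cE$ is $T$-sparse, and that
\[
\gamma\log(1/\varrho)+\varrho/\gamma+T+\gamma T^{1-s}/\varrho<c_\iota.
\]
Then every standard flow has a modification containing a copy with parameters $(\varrho,\gamma,T)$.
\end{lemma}
\begin{proof}
Here $o(1)$ refers to $c_\iota\to0$. Let $\mathbf d=\chi_1(8y)\uu_\sharp^{\varrho,\gamma}-\chi_5(y/\varrho^2)\uu$, and let $\sigma$ be a cutoff between $N(1/4)$ and $N(1/2)$. As before, $\uu+\sigma\mathbf d$ is stable on $[0,1/8]$. It is also stable on $[1/8,1]$, where $\mathbf d=O(\gamma)$.

Keep $p$ fixed at $y=1/4$. The other six moments at $y=1/4$ change by $o(1)$. Indeed, the only large term is the part of $G$ that is cubic in $\uu_\sharp^{\varrho,\gamma}$. It would be of order $\gamma^3/\varrho$, but it vanishes by Lemma \ref{vortices}(i). All other terms are $O(\gamma\log(1/\varrho))$.

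Take $h_1$ and $\chi$ as in the previous proof, and add $-\iota\gamma\varrho^{-2}h_1\chi\,\chi_3(y/\varrho^2)$ to $\Omega$. This produces the copy, over which
\[
\int_0^{5\varrho^2/2}D<g:=6\iota\gamma^2\chi/T.
\]
Let $\bar g(t)=\int g\,dz$, and let $\tilde g$ be its mollification at scale $1/8$. Then $\bar g\le C\iota\gamma^3/\varrho$. The support of $\bar g$ has measure at most $CT^{1-s}$ in any unit interval, so the integral of $\bar g$ over such an interval is $o(1)$. Take $\psi(z)\ge0$ of unit mass, supported in $|z|<1/4$, and set
\[
V^z=\int_{-\infty}^z(\bar g\psi-g),\qquad V^t=-\psi\int_{-\infty}^t(\bar g-\tilde g).
\]
Then $|V^z|\le C\iota\gamma^3/\varrho$, $V^t=o(1)$, and $-\p_zV^z-\p_tV^t=g-\psi\tilde g=g-o(1)$.

In the conduit $[4\varrho^2,5\varrho^2]$ we cancel the effect of the $h_1$ term on all moments except $p$, and we add $V^z$ to $G$. These changes occur where $\sigma=1$, and they are $O(\iota)$ in the units \eqref{scale}. In the conduit $[1/2,3/4]$ we cancel the $o(1)$ changes due to $\sigma\mathbf d$, and we add $V^t$ to $E$. Neither conduit changes the increment of $p$.

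The flow is now stable on $[0,1]$ and standard for $y\ge3/4$. By \eqref{energy},
\[
\int_0^1D=\iota/3+g-o(1).
\]
So $[0,1]$ is an exchange interval, and over the copy so is $[5\varrho^2/2,1]$. The claims about the pressure follow as before.
\end{proof}

\subsection{The cascade}\label{cascade}
Let $\cT$ and $s$ be as in Theorem \ref{main}, and let $\tau^{-2}$ be a large integer. Take the union of the intervals $[j\tau^{2k},(j+1)\tau^{2k}]$ that meet $\cT$, and fill in all gaps of length at most $6\tau^{2k}$. Call the result $\cT_k$. These sets decrease to $\cT$, and $\cT_k$ is $\tau^{2k}$-sparse with a constant $C_0$ that depends only on $\cT$.

We call the components $I_a$ of $\cT_k$ the \emph{nodes of generation} $|a|=k$. The \emph{children} of $a$ are the nodes of generation $k+1$ inside $I_a$. The \emph{units of $a$} are given by \eqref{scale} with parameters $(\tau^k,2^k,\tau^{2k})$, time being measured from the midpoint of $I_a$. In these units $I_a$ has bounded length, and we put
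\[
Q_a(\kappa)=\{y\le\kappa,\ |z|\le\kappa,\ \dist(t,I_a)\le\kappa\}.
\]

Fix $\iota$ so that both modifications are available. For large $n$, choose $\varrho\in[e^{-n^2}/2,e^{-n^2}]$ such that $\tau:=\varrho\varrho_1^n$ has $\tau^{-2}\in\mathbb N$. Put $\gamma=2^{1-n}$ and $T=\tau^2T_1^{-n}$. Then
\[
\gamma T^{1-s}/\varrho=\varrho^{1-2s}e^{O(n)}\to0\qquad\text{as }n\to\infty,
\]
because $s<1/2$. The other quantities in Lemma \ref{thin} also tend to zero. We fix $n$ so large that this lemma applies and
\begin{equation}\label{tau}
\tau^{1-2s}\ll1.
\end{equation}

Suppose that a flow is the standard column near $Q_a(2)$, and let $\cE=\cT_{k+1}\cap I_a$. Apply Lemma \ref{thin}, and then Lemma \ref{boost} $n$ times, each time inside the latest copy. The last copy has parameters $(\tau,2,\tau^2)$. Thus the new flow is the standard column near $Q_{a'}(2)$, in the units of $a'$, for every child $a'$.

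Starting from generation $0$ and iterating, we obtain a smooth, weakly admissible flow on a neighbourhood of $\{y=z=0\}\times\cT$, with this set removed. It is stable on the axis.

We shall work in the \emph{charts} $U_a$, where $U_a$ is the closure of $Q_a(2)\setminus\bigcup_{a'}Q_{a'}(1/2)$ and $a'$ runs over the children. Only finitely many configurations $(I_a,\cE)$ occur in node units, and we make the same choices for equal configurations. The flow is then of \emph{finite type}: only finitely many different functions occur among its restrictions to the charts, in node units, with $p$ taken modulo functions of $t$. Bounds and strict inequalities for objects of finite type are automatically uniform. In what follows we discard finitely many generations whenever convenient.

Let $\chi_a$ be a product cutoff between $Q_a(1)$ and $Q_a(5/4)$. The functions $\phi_a=\chi_a-\sum_{a'}\chi_{a'}$ form a partition of unity subordinate to the charts. The function
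\[
q(z,t)=\sum_a\tau^{2|a|}\phi_a(0,z,t)
\]
is the local unit of $y$ on the axis. The \emph{window} of $a$ is the part $3/2\le y\le2$ of $Q_a(2)$. It is a conduit, and all later changes of the profile there will be small in $C^0$.

In $U_a$ we write $\ep=2^{-|a|}$. A function is \emph{negligible} if it is $O(\ep^N)$ for every $N$, together with all its derivatives. A change of units costs a fixed power of $\ep$, so this notion does not depend on the units.

The next lemma stops perturbations of one generation from affecting distant generations.

\begin{lemma}[Restoring the moments]\label{restore}
Perturb the profile and the axis pressure by functions of finite type, the perturbation being $C^0$-small in the windows. Let $\dot{\mathfrak m}$ be the change of the first five integrands in \eqref{mom}. Put $\Delta_a(y)=\int_0^y\phi_a\dot{\mathfrak m}$, with $\phi_a(0,\cdot)\dot p_0$ added to the pressure component. Suppose that the $\Delta_a(3/2)$ are small in $C^1_{z,t}$. Then, after adding bumps of the same order in the windows, the perturbed profile and axis pressure belong to a flow of finite type. Its five moments change by a sum of terms supported in the $U_a$, the $a$-th being $\Delta_a$ plus the contribution of the $a$-th bump.
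\end{lemma}
\begin{proof}
Use Lemma \ref{conduit} to change the increments across the window of $a$ by $-\Delta_a(3/2)$. The $a$-th term then vanishes for $y\ge2$, and it vanishes below the support of $\phi_a$. The changes in $A$ and $B$ are given by \eqref{AB}.
\end{proof}
In particular, the stress changes little wherever the profile changes little and the $\Delta_a(y)$ are small in $C^1_{z,t}$.

\section{The axis}\label{s4}
Waves cannot act on the axis. We therefore need a core in which $\sT=\nu\sS$, and its edge must be unstable. Near the axis $A\approx\alpha y^2$ and $B\approx\beta y$, where
\[
\alpha=\Omega_t+W\Omega_z-W_z\Omega,\qquad\beta=W_t+WW_z+p_z\qquad\text{at }y=0.
\]
If $\alpha<0$ and $\beta<0$, the axial shear makes the edge unstable. However, $\beta<0$ everywhere would make $\int W\,dz$ decrease by an ever larger amount at each generation, and the flow could not recover from a singularity. So we allow $\beta$ to change sign in one zone per node. There $\Omega$ will decay so quickly that the edge is unstable by Rayleigh's criterion $\Gamma_y<0$.

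\subsection{Data on the axis}
In the units of $a$, let
\[
\cZ_a(\kappa)=\{0.6-\kappa\le z\le0.9+\kappa,\ \dist(t,I_a)\le0.6+\kappa\}.
\]
Let $\cZ\subset\cZ'\subset\cZ''$ be the unions of these sets for $\kappa=0$, $0.01$ and $0.05$. Let $p_0$ be the axis pressure of the cascade. Below, $m,w,P$ have the units of $1/\Omega,W,p$.

\begin{lemma}\label{axis}
There is $P>0$ of finite type such that, for every large $\Lambda$, there are Gevrey functions $m>0$ and $w$ of finite type with the following properties.
\begin{enumerate}
\item[(i)] $m_t+(wm)_z>0$.
\item[(ii)] The function $\beta=w_t+ww_z+(p_0-P)_z$ is Gevrey, and it is negative outside the interior of $\cZ$.
\item[(iii)] On $\cZ_a(0.05)$ we have $w=0$, $m$ is a constant multiple of $e^{\Lambda t}$, and $\beta$ does not depend on $\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
We work in the units of $a$. Let $t_a=\max I_a+0.8$. Let $m_a(t)\le2$ have positive derivative and equal $e^{\Lambda(t-t_a)}$ for $t\le t_a$. For a large constant $P_0$, the \emph{background} of $a$ is
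\[
(m,w,P)=(m_a,\,0,\,P_0(3+z)).
\]
It suffices to modify the background inside $Q_a(1)$ so that near each $Q_{a'}(2)$ it becomes the background of the child $a'$.

\emph{The pressure.} Let $P=P_0\big(3+z+\chi(t)P_1(z)\big)$. Here $\chi=1$ for $\dist(t,I_a)\le1/2$, and $\chi$ is supported where this distance is less than $0.6$. The function $P_1\ge0$ is supported in $(-0.9,0.9)$ and is nondecreasing for $z\le0.6$. It satisfies $3+z+P_1=4\tau^{-2}(3+z/2\tau)$ for $|z|\le5\tau$.

\emph{The velocity.} We let $w=0$ except during one \emph{flush} before each child. The flush takes place between the times $\min I_{a'}-2.9\tau^2$ and $\min I_{a'}-2.6\tau^2$. During it, $w$ is the velocity of the motion $\xi\mapsto\xi+\psi(t)(\Xi(\xi)-\xi)$, where $\psi$ increases from $0$ to $1$. The diffeomorphism $\Xi$ is the identity for $|\xi|\ge1/4$ and satisfies
\[
|\Xi-\xi|\le C\tau,\qquad\Xi'\ge1-C\tau,\qquad\Xi'=\kappa\ \text{ on }\Xi^{-1}([-6\tau,6\tau]).
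\]
The factor $\kappa$ can be as large as we wish. The acceleration $w_t+ww_z$ is $O(\tau^{-3})$, independently of $\kappa$. So we can fix $P_0$, independently of $\kappa$ and $\Lambda$, such that (ii) holds. There are $O(\tau^{-2s})$ children, so by \eqref{tau} any succession of flushes compresses lengths by a factor of at most $2$.

\emph{The function $m$.} If $Z(\xi,t)$ is the flow map of $w$, then (i) says that $mZ_\xi$ has positive derivative along trajectories. Start with
\[
mZ_\xi=(1-\chi(\xi))m_a+\chi(\xi)\tilde m.
\]
Here $\chi$ is a cutoff between $[-1/4,1/4]$ and $[-1/2,1/2]$. The function $\tilde m(t)\le\min(m_a,\tau^2)$ has positive derivative and equals $m_a$ for $t\le\min I_a-0.9$.

Treat the children in order of time. The background $m'$ of $a'$ is at most $\tau^2$ and has positive derivative. By taking $\kappa$ large in the flush of $a'$, we ensure that $m<m'$ and $m_t<m'_t$ on the set where $|z|\le6\tau$ and $\dist(t,I_{a'})\le2.5\tau^2$. On this set $w=0$. We can therefore add a nonnegative source to the continuity equation there, so that $m=m'$ near $Q_{a'}(2)$ and $m$ increases by at most $2\tau^2$.

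After the last child, $m\le C\tau^{2-2s}<1$ for $|z|\le1/4$. Hence $m\le m_a$ for $t\ge t_a$. Finally replace $m$ by $(1-\psi)m+\psi m_a$, where $\psi(t)$ increases from $0$ to $1$ in $(t_a,t_a+0.1)$. This preserves (i) and restores the background. None of the changes to $m$ and $w$ meets $\cZ_a(0.05)$, which gives (iii).
\end{proof}

\subsection{The viscous core}
\begin{lemma}[The core]\label{core}
Fix a sufficiently large $\Lambda$. There is a positive function $\hat y_e(z,t)$ of finite type with the following properties. For $\eta>0$ and all sufficiently small $\nu>0$, put $y_e=\nu\hat y_e$. There is a flow $\uu^c$ of finite type on $\{y\le5y_e/4\}$ with $\sT=\nu\sS$ and
\[
(\Omega^c,W^c,p^c)|_{y=0}=(1/\eta m,\ w,\ p_0-P).
\]
As $\nu\to0$, the pair $(\eta\Omega^c,W^c)$ converges smoothly in $(\hat y,z,t)$, where $\hat y=y/\nu$, to a limit $(\Omega^*,W^*)$ independent of $\eta$. Continue this limit beyond $\hat y_e$ as a constant in $\hat y$. Define $A^*,B^*$ by \eqref{ABy} in the variable $\hat y$, with $p=p_0-P$. Then, for some $c>0$:
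\begin{enumerate}
\item[(a)] $\Omega^*>0$ and $\Omega^*_{\hat y}<0$ on $[0,\hat y_e]$, and $A^*\le-c\hat y^2$ for all $\hat y$.
\item[(b)] Over $\cZ'$ we have $A^*+4\hat y\Omega^*\le-c\hat y^2$ for $\hat y\ge\hat y_e$.
\item[(c)] Outside $\cZ$ we have $B^*\le-c\hat y$ for all $\hat y$.
\end{enumerate}
Moreover, the profile and pressure of $\uu^c$ can be corrected by terms that are $O(\ep^2)$ in node units, with all derivatives, so that the Navier--Stokes residual of the associated velocity is negligible.
\end{lemma}
The proof is given in Section \ref{s7}. Let $1/m^0$ and $w^0$ be the values of $\Omega^*$ and $W^*$ at $\hat y_e$. Fix $g(z,t)\le0$ of finite type, with the units of $W_y$, that vanishes near $\cZ$ and is negative outside the interior of $\cZ'$.

\begin{lemma}\label{spike}
For small $\eta$ there is a weakly admissible flow of finite type with axis values $(1/\eta m^0,\,w^0,\,p_0-P)$. Near the axis it is stable, $W_y=g$ and $F=0$.
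\end{lemma}
\begin{proof}
Let $\uu$ be the cascade. It is stable for $y\le y_*:=cq$ if $c$ is small. Set
\[
\omega(x)=\big((1+x)(1+x/R)\big)^{-1/2}.
\]
Then $-\omega'(2x\omega)'$ is positive, and it is at least $x^{-2}/11$ on $[1,R]$. Also $\int_0^\infty\omega^2\le C\log R$. Let $v$ be a cutoff that equals $1$ on $[0,1]$, vanishes beyond $R$, and has $|v'|\le2/(x\log R)$. Put
\[
\Omega_1=1/\eta m^0-\Omega|_{y=0},\qquad y_1=P\Big/\Big(\Omega_1^2\int_0^\infty\omega^2\Big)\asymp\eta^2q,
\]
and add to $\uu$ the spike
\[
\big(\Omega_1\omega(y/y_1),\ (w^0-W|_{y=0})\,v(y/y_1)\big).
\]
By (F1) the spike is stable provided that $(w^0-W|_{y=0})^2\ll P\log R$. We ensure this by fixing $R$ large.

Cut the spike off in $[y_*/4,y_*/2]$, where it is $O(\eta)$. Also add $\chi_1(2y/y_1)(gy-W+W|_{y=0})$ to the second component. This term has bounded slope, while the spike permits slopes of order $1/y_1$ on its support. So for small $\eta$ the new profile is stable on $[0,y_*]$.

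The integral of $\Omega^2$ increases by $P+o(1)$. We lower the axis pressure by $P$. For $y\ge y_*/2$ the changes of all seven integrals are then $o(1)$ in $C^1_{z,t}$, and we apply Lemma \ref{restore}. The conditions of weak admissibility persist for $y\ge y_*/2$. By \eqref{energy}, $\int_0^{y_*}(D+F_y)$ is still positive.

Letting $\hat y\to\infty$ in Lemma \ref{core}(a),(c) shows that the new flow has $\alpha<0$, and that $\beta<0$ on the support of $g$. Thus $D=A\Omega_y+Bg>0$ for small $y>0$. We cut $F$ off near the axis, which does not change the last integral. Averaging then gives the required flux.
\end{proof}

\section{From weak admissibility to instability}\label{s5}
\subsection{Removing the flux}
\begin{lemma}\label{noflux}
There is an admissible flow $\uu^0$ of finite type that agrees with the flow of Lemma \ref{spike} near the axis.
\end{lemma}
\begin{proof}
We remove $\phi_aF$ from the flux by a perturbation supported in $U_a$. We do this first for all nodes of even generation, and then for all nodes of odd generation.

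Let $\mathbf s=(\Omega_y,W_y)$, $\mathbf s^\perp=(-W_y,\Omega_y)$ and $\mathsf G=\operatorname{diag}(1/2y,1)$. Adding $\Phi$ to $(J,\Psi)$ changes $\mathbf s$ by $(\mathsf G\Phi_y)_y$. For small $\epsilon$ we take
\[
\Phi=\epsilon f_1\mathbf s^\perp+\epsilon^2\big(f_2\,\mathbf s/|\mathbf s|^2+f_3\mathbf s^\perp\big).
\]
The $f_i$ depend on $(y,z,t)$ and periodically on $\vartheta=t/\epsilon^2$. They are supported at stable points away from the axis.

Let $\chi$ be a cutoff that equals $1$ on the support of $\phi_aF$ and is supported close to it. Start with
\[
f_1=\chi\cos\Big(\vartheta+\int_0^y\frac{2\phi_aF}{\mathbf s^\perp\cdot\mathsf G\mathbf s^\perp}\Big).
\]
Add a bump times $\cos\vartheta$ in one half of the window of $a$, and a bump times $\sin\vartheta$ in the other half. By Lemma \ref{conduit} we can choose them so that the total increments of $p,\Pi,K$ are unchanged to first order in $\epsilon$.

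Write $\langle\cdot\rangle$ for the mean in $\vartheta$, and $\Phi_1=f_1\mathbf s^\perp$. The two bumps have disjoint supports, so they do not contribute to $\langle\p_\vartheta f_1\,\p_yf_1\rangle$. Therefore
\[
\big\langle\p_\vartheta\Phi_1\cdot(\mathsf G\p_y\Phi_1)_y\big\rangle=\p_y\big(\langle\p_\vartheta f_1\,\p_yf_1\rangle\,\mathbf s^\perp\cdot\mathsf G\mathbf s^\perp\big)=(\phi_aF)_y.
\]
So there is a periodic $f_2$ with $\p_\vartheta f_2+\p_\vartheta\Phi_1\cdot(\mathsf G\p_y\Phi_1)_y=(\phi_aF)_y$. Finally, Lemma \ref{conduit} and the implicit function theorem give $f_3$, supported in the window and smooth uniformly in $\epsilon$, that restores the three increments exactly.

With the axis pressure unchanged, the flow changes only in $U_a$ and away from the axis. By \eqref{AB}, $(A,B)$ changes by $\Phi_t+O(\epsilon)$. Since $\mathbf s^\perp\cdot\mathbf s=0$, the dissipation changes by $(\phi_aF)_y+O(\epsilon)$. The shear changes by $O(\epsilon)$, and so does the stress outside the support of $\Phi$. Hence, for small $\epsilon$, the new flow is weakly admissible with flux $F-\phi_aF$. When no flux remains, it is admissible by (F2).
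\end{proof}

\subsection{Attaching the core}
Let $\zeta(x)$ be smooth and nondecreasing, with $\zeta=0$ for $x\le0$, $\zeta=e^{-1/x}$ for small $x>0$, and $\zeta=1$ for $x\ge1$. From now on
\[
x=(y-y_e)/\ell y_e,
\]
where $\ell\in(0,1/8)$ is a constant.

\begin{lemma}\label{attach}
For small $\nu$, and then small $\ell$, there is a flow of finite type that equals $\uu^c$ for $x\le0$ and is $\nu$-admissible for $x>0$. At $x=0$ it is unstable, and
\[
\hat\sT:=(\sT-\nu\sS)/\zeta
\]
has a limit in the open cone of \textnormal{(F4)}. The derivatives of $\hat\sT$ and of $(\uu-\uu^c)/\zeta$ are bounded near $x=0$ by negative powers of $x$.
\end{lemma}
\begin{proof}
Define $\uu$ by the axis values of $\uu^c$ and
\[
\uu_y=(1-\zeta)\uu^c_y+\zeta\uu^0_y.
\]
For $x\ge1$ the difference $\uu-\uu^0$ is independent of $y$. By the choice of $m^0$ and $w^0$, it is small with all derivatives. Cut it off in $[y_0q,2y_0q]$, where $y_0$ is small but independent of $\nu$, and apply Lemma \ref{restore}. For $y\ge y_0q$ the flow is $\nu$-admissible by openness.

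For $x\ge1$ and $y\le y_0q$ the flow is stable, and \eqref{AB} gives
\[
A=\nu^2\eta^{-1}A^*(y/\nu)+\big(o(1)+O(y)\big)y^2,\qquad B=\nu B^*(y/\nu)+\big(o(1)+O(y)\big)y.
\]
By (F2) we need $(A+4\nu y\Omega)\Omega_y+Bg>0$. Over $\cZ'$ the first term is positive by Lemma \ref{core}(b), and the second is nonnegative by (c). Elsewhere $Bg\ge cy$, while the first term is at least $-C\nu y$ by (a). This argument also applies at $y=y_e$ in the limit $\ell\to0$.

Now fix $\nu$ and consider the layer $0\le x\le1$. Let $\sS^c$ and $\sS^0$ be the shears of $\uu^c$ and $\uu^0$ at $y_e$. The shear $\sS^c$ is unstable. Over $\cZ'$ this holds because (b) gives $\Gamma^c_y<0$. Elsewhere (c) gives $(W_y^c)^2\ge c\nu^{-2}$, whereas $\Omega^c_y\Gamma^c_y=O(\nu^{-1})$.

Since $\int_0^x\zeta\le Cx^2\zeta$, formula \eqref{AB} shows that in the layer
\[
\sS=(1-\zeta)\sS^c+\zeta\sS^0+O(\ell),\qquad\sT=\nu\sS^c+O(\ell),\qquad\hat\sT=\nu\mathsf d+O(\ell),
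\]
where $\mathsf d=\sS^c-\sS^0$. It also gives the stated derivative bounds. It remains to check the segment from $\sS^0$ to $\sS^c$ when $\ell=0$.

The expression $\sT\cdot\sS+2\nu\Omega\sS^\theta$ in (F2) is linear in $\sS$. It is positive at $\sS^0$ by the previous paragraph, and at $\sS^c$ by instability. Hence it is positive on the segment.

The two inequalities of (F4), with $\sT'=\mathsf d$, hold at $\sS^0$, because this point is stable and $\nu$-admissible. As $\sS$ moves towards $\sS^c$, the quantity $\sS\times\mathsf d$ is constant, while $\mathsf d\cdot\sS$ and $-\sS^\theta$ increase. So these inequalities also hold on the whole segment.
\end{proof}

\subsection{Making the shear unstable}
We use the fundamental lemma of convex integration \cite[\S2.4.1]{Gromov} in the following form. Let $\mathcal P$ be a manifold, and let $O\subset\mathcal P\times\RR^2$ be open with connected fibres. Let $\sS:\mathcal P\to\RR^2$ be smooth, with values in the convex hulls of the fibres. Suppose that $O$ has a smooth section that equals $\sS$ near a closed set $\mathcal K$. Then there is a smooth family of loops in the fibres that have mean $\sS$ and are constant near $\mathcal K$.

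\begin{lemma}\label{unstable}
In Lemma \ref{attach} we can arrange that all points with $x\ge0$ are unstable.
\end{lemma}
\begin{proof}
Let $\mathcal P\subset\RR^4$ be the set of $\nu$-admissible values of $(\sS/\Omega,\sT/\nu\Omega)$. These ratios are the same in the units of every node. We normalise $\Omega=\nu=1$. The fibre of $O$ is the set of unstable shears that are $\nu$-admissible for the given $\sT$.

By \eqref{adm} this fibre has the form $\{\rho\mathsf N:b(\mathsf N)<\rho<\rho_*(\mathsf N)\}$, where $\mathsf N$ runs over the arc $0<b(\mathsf N)<\sT\cdot\mathsf N$. So it is connected. A section can be chosen on the ray through $\sS$ by a partition of unity.

Suppose that $\sS$ lies in the disc $|\sS|^2\le-2\sS^\theta$. Consider the line through $\sS$ on which $(\sT+2e_\theta)\cdot\sS$ is constant, hence positive. Its points just outside the disc, on either side, belong to the fibre. So $\sS$ is in the convex hull of the fibre.

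Let $\mathcal K$ be the set of values taken by the flow for $0<x\le x_0$, with $x_0$ small. It is closed in $\mathcal P$ and consists of unstable values. We obtain loops $\sS(\vartheta)$, $\vartheta\in\RR/\mathbb Z$, at every point of the flow, and they are constant for $x\le x_0$.

Define $f_1,f_2$, of zero mean in $\vartheta$, by $(2\p_\vartheta f_1,\sqrt{2/y}\,\p_\vartheta f_2)=\sS(\vartheta)-\sS$. Add $N^{-1}(f_1,f_2)$, evaluated at $\vartheta=N\log y$, to the profile, and apply Lemma \ref{restore}. We take $N\log\tau^2\in\mathbb Z$, so that the result is of finite type. The flow is unchanged for $x\le x_0$. Elsewhere $\Omega$ and $\sT$ change by $O(1/N)$, and the new shear is $\sS(N\log y)+O(1/N)$. A large $N$ gives the claim.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s6}
We fix $\nu$ and the flow of Lemma \ref{unstable}. Any other viscosity is obtained by a dilation of space, which does not affect $\cT$. Our task is to add waves whose mean stress is $\sT-\nu\sS=\zeta\hat\sT$, and then to make the remaining error negligible. We follow the scheme of \cite{OAI}.

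In the units of a node of generation $k$, with $\ep=2^{-k}$, the Navier--Stokes residual becomes
\[
\mathcal N(v,\pi)=\ep\p_tv+(v\cdot\nabla)v+\nabla\pi-\ep\nu\Delta v,\qquad\nabla=(\p_r,\,r^{-1}\p_\theta,\,\ep\p_z).
\]
The velocity of a flow is $(-\ep\Psi_z/r,\,r\Omega,\,W)$. We fix $\delta=1/100$. We write $f\prec g$ if $|f|\le Ck^Cg$, with $C$ independent of the node. All statements concern large $k$, and they hold modulo negligible terms.

\subsection{Fast variables}
Let $\mathsf J=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, with eigenvalues $\varpi>1$ and $\varpi^{-1}$ and corresponding eigenvectors $\mathbf v_1,\mathbf v_2$. We let the corrections depend on an extra variable $Y\in\mathbb T^2$. At the end we substitute
\[
Y=t\mathbf v_1+y^{-d}\mathbf v_2\quad\text{(in the original units)},\qquad\text{where }\tau^{2-2d}=2^{1+2\delta}.
\]
In generation $k$ we use $Y_k=\mathsf J^{i_k}Y$, where $i_k$ is an integer with $\varpi^{i_k}\tau^{2k}\asymp\ep^{-1}k^{-2}$. The differences $i_{k+1}-i_k$ are bounded.

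By the chain rule, $\ep\p_t$ and $\p_r$ in $\mathcal N$ are to be replaced by $\ep\p_t+\mathfrak d_t$ and $\mathrm D_r=\p_r+\mathfrak d_r$, where
\[
\mathfrak d_t=L_k^{-1}\mathbf v_1\cdot\p_{Y_k},\quad L_k\asymp k^2,\qquad\mathfrak d_r=N_k(r)\,\mathbf v_2\cdot\p_{Y_k},\quad|N_k|\asymp k^2\ep^{-2\delta}.
\]

A function of $(r,z,t,Y)$ has \emph{order $\kappa$ with weight $\omega$} if
\[
\p_{r,z,t}^\alpha\p_{Y_k}^\beta f\prec\ep^{\kappa-\delta|\alpha|}\omega\qquad\text{for all }\alpha,\beta.
\]
Let $\cM^\kappa$ consist of the functions of order $\kappa$ with weight $\zeta$ that vanish for $x<ck^{-2}$, for some $c>0$. In the region $x\ge ck^{-2}$ all derivatives of $\zeta$ are $\prec\zeta$, and those of $\hat\sT$ are $\prec1$. In the region $x\le Ck^{-2}$ the function $\zeta$ is negligible.

The slopes of $\mathbf v_1$ and $\mathbf v_2$ are quadratic irrationals. So $\mathfrak d_t$ and $\mathfrak d_r$ can be inverted by Fourier series on functions of zero mean in $Y$, with a finite loss of $Y$-derivatives. On such functions
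\begin{equation}\label{inv}
\mathfrak d_t^{-1}:\cM^\kappa\to\cM^\kappa,\qquad\mathfrak d_r^{-1}:\cM^\kappa\to\cM^{\kappa+2\delta},\qquad\mathrm D_r\mathfrak d_r^{-1}-1:\cM^\kappa\to\cM^{\kappa+\delta}.
\end{equation}

We split the cylindrical components of a residual into three parts. The \emph{wave part} has zero mean in $\theta$. The \emph{oscillatory part} is independent of $\theta$ and has zero mean in $Y$. The \emph{slow part} is the mean $\langle\cdot\rangle$ in $(\theta,Y)$. We keep the slow part in the form
\begin{equation}\label{slow}
r\langle\mathcal N^\theta\rangle=\cA_y+\ep\cA'_z,\qquad\langle\mathcal N^z\rangle=\cB_y+\ep\cB'_z,\qquad\langle\mathcal N^r\rangle=\cC.
\end{equation}
A divergence-free fluctuation $v'$ with $\langle v'\rangle=0$ contributes through $R=\langle v'\otimes v'\rangle$. It adds $r^2R^{r\theta}$, $rR^{\theta z}$, $rR^{rz}$, $R^{zz}$ to $\cA,\cA',\cB,\cB'$, respectively, and it adds a first-order expression in $R$ to $\cC$. We may always \emph{regauge}, that is, replace $(\cA,\cA')$ by $(\cA+\ep X_z,\,\cA'-X_y)$, and likewise for $\cB$.

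Add to our flow the $O(\ep^2)$ correction of Lemma \ref{core}, cutting off $\dot\Psi,\dot J,\dot p$ between $9y_e/8$ and $5y_e/4$. Call the resulting velocity $v^B$. By \eqref{ABy} its residual has the form \eqref{slow}, and the quantities
\begin{equation}\label{base}
\cA-\ep\zeta r^2\hat\sT^\theta,\qquad\cB-\ep\zeta r\hat\sT^z,\qquad\cA',\quad\cB',\quad\cC
\end{equation}
are $O(\ep^2)$. Regauge so that $\cA'=\cB'=0$ for $y\le9y_e/8$. In that region $\cA$ and $\cB$ are integrals of the residual from the axis. The corrected core has negligible residual, and $\uu-\uu^c$ carries the weight $\zeta$. So the quantities \eqref{base} belong to $\cM^2$.

\subsection{Pulses}
Multiply $\phi_a(\sum_{a'}\phi_{a'}^2)^{-1/2}$ by a quadratic partition of unity with mesh $\ep^\delta$ in $(r,z,t)$. Keep the pieces whose supports meet $\{x\ge k^{-2}\}$. Their squares sum to $1$ for $x\ge2k^{-2}$. Each piece is given two \emph{labels} $\gamma$, with signs $\pm$, and is denoted by $\chi_\gamma$.

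Each label overlaps boundedly many others. So we can colour the labels with finitely many colours, overlapping labels receiving different colours. Assign to the colours generic points $c_j\in\mathbb T^2$. Then $\mathsf J^ic_j\ne c_{j'}$ for $j\ne j'$ and for all $i$ in the bounded range that occurs between neighbouring generations. Give the label $\gamma$ of colour $j$ the rectangle
\[
Y_k=c_j+\xi_1\mathbf v_1+\xi_2\mathbf v_2,\qquad|\xi_1|,|\xi_2|<\xi_0.
\]
For a small fixed $\xi_0$, the products of $\operatorname{supp}\chi_\gamma$ with these rectangles are pairwise disjoint. Thus different labels never interact.

On a rectangle put $\vartheta=L_k\xi_1\in(-L,L)$, where $L=\xi_0L_k\asymp k^2$. Then $\mathfrak d_t\vartheta=1$ and $\mathfrak d_r\vartheta=0$. Let $\psi_\gamma(Y)$ be a fixed product cutoff that is supported in the rectangle and equals $1$ on its middle half.

Freeze $r,\Omega,\sS$ at a point of $\operatorname{supp}\chi_\gamma$. For a large constant $\kappa_*$, let $\kappa(\vartheta)=\pm\kappa_*(1+\vartheta/2L)$. Choose an orthonormal basis $\mathbf n,\mathbf e$ of the $(\theta,z)$-plane, within $O(1/L)$ of $\mathsf N,\mathsf N^\perp$, such that $\sS\cdot\mathbf e=-\kappa'$. By instability, the numbers
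\[
b_0=-2\Omega\mathbf n^\theta,\qquad c_0=\sS\cdot\mathbf n-b_0
\]
are positive, uniformly in the label. Put
\[
\kk(\vartheta)=k_0(\kappa e_r+\mathbf e),\qquad\ep\nu k_0^2=\sqrt{b_0c_0}\,(1+\kappa_*^2)^{-3/2}.
\]
Let $m_\gamma$ be a nonzero integer within distance $1$ of $k_0r\mathbf e^\theta$. The phase is
\[
\varphi_\gamma=m_\gamma\theta+k_0\mathbf e^zz/\ep+k_0\kappa(0)r-\vartheta\,(m_\gamma\Omega+k_0\mathbf e^zW),
\]
where $r$ and the profile $(\Omega,W)$ of $v^B$ are now \emph{not} frozen. Differentiating shows that, on $\operatorname{supp}\chi_\gamma$ and with weight $1$,
\begin{equation}\label{phase}
\nabla\varphi_\gamma-\kk\ \text{ has order }\delta-\tfrac12,\qquad(\ep\p_t+\mathfrak d_t+v^B\cdot\nabla)\varphi_\gamma\ \text{ has order }\tfrac12.
\end{equation}

For a wave $\mathbf ae^{il\varphi_\gamma}$ with pressure $\hat\pi e^{il\varphi_\gamma}$, where $l\ne0$, the principal part of the linearised equations is
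\begin{equation}\label{ode}
\p_\vartheta\mathbf a+\mathsf M\mathbf a+\ep\nu l^2|\kk|^2\mathbf a+il\hat\pi\kk=\mathbf f,\qquad\kk\cdot\mathbf a=0.
\end{equation}
Here $\mathsf M\mathbf a=(-2\Omega\mathbf a^\theta,\,(2\Omega+\sS^\theta)\mathbf a^r,\,\sS^z\mathbf a^r)$ has frozen coefficients. Set
\[
\lambda=\sqrt{b_0c_0/(1+\kappa^2)},\qquad\mathcal P(\vartheta)=\exp\int_0^\vartheta(\lambda-\ep\nu|\kk|^2).
\]
The integrand vanishes at $0$, and its derivative is comparable to $-1/L$. Hence
\[
e^{-C\vartheta^2/L}\le\mathcal P\le e^{-c\vartheta^2/L}.
\]
In particular $\mathcal P$ is negligible for $|\vartheta|\ge L/2$.

\begin{lemma}\label{pulse}
The propagator of \eqref{ode} from $\vartheta'$ to $\vartheta\ge\vartheta'$ is bounded by $C\mathcal P(\vartheta)/\mathcal P(\vartheta')$. For $l=1$ there is a real homogeneous solution $\mathbf a_\gamma$ with $\mathbf a_\gamma^r\asymp|\mathbf a_\gamma|\asymp\mathcal P$. Let $\mathsf d_\gamma=-\frac12\langle\psi_\gamma^2\mathbf a_\gamma^r(\mathbf a_\gamma^\theta,\mathbf a_\gamma^z)\rangle$. If $\kappa_*$ is large, the two vectors $\mathsf d_\pm$ of a piece have length $\asymp1/k$ and uniformly independent directions. On the support of the piece,
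\[
\hat\sT=\alpha_+^2\mathsf d_++\alpha_-^2\mathsf d_-\qquad\text{with }\alpha_\pm^2\asymp k.
\]
\end{lemma}
\begin{proof}
Write $\mathbf a=\mathbf a^r(e_r-\kappa\mathbf e)+\mathbf a^{\mathbf n}\mathbf n$, and set
\[
X_1=(1+\kappa^2)\mathbf a^r,\qquad X_2=-\sqrt{b_0(1+\kappa^2)/c_0}\ \mathbf a^{\mathbf n}.
\]
Take the scalar product of the homogeneous equation with $e_r-\kappa\mathbf e$ and with $\mathbf n$. Using $\sS\cdot\mathbf e=-\kappa'$, we get
\[
X_1'=\lambda X_2-\ep\nu l^2|\kk|^2X_1,\qquad X_2'=\lambda X_1-\ep\nu l^2|\kk|^2X_2+\frac{\kappa\kappa'}{1+\kappa^2}X_2.
\]
Since $\kappa'=O(1/L)$, this gives the bound on the propagator.

If $X_1=X_2>0$ at $\vartheta=-L$, the Riccati equation for the ratio gives $X_2/X_1=1+O(1/L)$ throughout. After normalisation, $X_1\asymp\mathcal P$. The function $\mathcal P^2$ is concentrated on $|\vartheta|\lesssim\sqrt L$, where $\kappa=\pm\kappa_*+o(1)$. Thus $\mathsf d_\pm$ is a factor $\asymp L^{-1/2}$ times
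\[
\sqrt{c_0(1+\kappa_*^2)/b_0}\ \mathsf N\pm\kappa_*\mathsf N^\perp+o(1).
\]
As $\kappa_*\to\infty$, these directions tend to the edges of the cone in (F4). The vector $\hat\sT$ lies uniformly inside that cone, which proves the last claim.
\end{proof}

Let $\cW^\kappa$ consist of the real sums $\sum_\gamma\sum_lf_{\gamma,l}e^{il\varphi_\gamma}$, with $l\ne0$ in a fixed finite range. Each coefficient is supported in the product of $\operatorname{supp}\chi_\gamma$ with its rectangle, and has order $\kappa$ with weight $\sqrt\zeta\,\mathcal P$. (Superscripts on $\cM$ and $\cW$ are unrelated to the function $\kappa(\vartheta)$.) Since $m_\gamma\ne0$, these sums have zero mean in $\theta$.

If $w\in\cW^\kappa$ and $w'\in\cW^{\kappa'}$ are divergence free and $v\in\cM^{\kappa'}$, then
\begin{equation}\label{prod}
(w\cdot\nabla)w'\in\cW^{\kappa+\kappa'-2\delta}+\cM^{\kappa+\kappa'-2\delta},\qquad(v\cdot\nabla)w+(w\cdot\nabla)v\in\cW^{\kappa+\kappa'-1/2}.
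\end{equation}
In the first relation no factor $\ep^{-1/2}$ is lost. Indeed, only equal labels interact, and incompressibility gives $il\,w_{\gamma,l}\cdot\nabla\varphi_\gamma=-\operatorname{div}w_{\gamma,l}$.

We \emph{realise} a solution of \eqref{ode} by cutting it off where $|\vartheta|\ge L/2$ and taking
\begin{equation}\label{curl}
\operatorname{curl}\Big(\frac{i\,\kk\times\mathbf a}{l|\kk|^2}\,e^{il\varphi_\gamma}\Big).
\end{equation}
Suppose that $\mathbf a$ and $\mathbf f$ have order $\kappa$ with weight $\sqrt\zeta\,\mathcal P$. Then $\hat\pi$ has order $\kappa+1/2$, and \eqref{curl} equals $\mathbf ae^{il\varphi_\gamma}$ modulo $\cW^{\kappa+\delta}$. The linearisation of $\mathcal N$ at $v^B$ maps this velocity and its pressure to $\mathbf fe^{il\varphi_\gamma}$, again modulo $\cW^{\kappa+\delta}$.

To verify the last claim we list the errors. Freezing the coefficients, and replacing $\nabla\varphi_\gamma$ by $\kk$, each gain $\delta$. The transport defect in \eqref{phase} gains $1/2$. The slow transport of the amplitude, and the $O(\ep)$ entries of $\nabla v^B$, gain at least $1-2\delta$. Viscous and pressure terms in which a derivative falls on an amplitude or on the frame gain at least $1/2-2\delta$. The cutoff in $\vartheta$ produces a negligible error.

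\subsection{The iteration}
Let $w^0$ be the realisation of
\begin{equation}\label{primary}
\sum_\gamma\sqrt{\ep\zeta}\,\chi_\gamma\alpha_\gamma\psi_\gamma\mathbf a_\gamma\cos\varphi_\gamma\in\cW^{1/2}.
\end{equation}
We say that a pair $(v,\pi)$, with $v$ divergence free and $v-v^B-w^0\in\cW^{1/2+\delta}+\cM^{3/4}$, has \emph{accuracy} $\sigma\ge0$ if
\begin{enumerate}
\item[(I)] the wave part of its residual is in $\cW^{1/2+\delta+\sigma}$;
\item[(II)] $\cA,\cB\in\cM^{1+\delta+\sigma}$;
\item[(III)] $\cA',\cB',\cC$ and the oscillatory part are in $\cM^{1-2\delta+\sigma}$.
\end{enumerate}
By Lemma \ref{pulse}, $\langle w^{0,r}(w^{0,\theta},w^{0,z})\rangle=-\ep\zeta\hat\sT$ modulo $\cM^{1+\delta}$. Together with \eqref{base} and \eqref{prod}, this shows that $v^B+w^0$ has accuracy $0$.

\begin{lemma}\label{iterate}
Accuracy $\sigma$ can be improved to accuracy $\sigma+\delta$ by corrections in $\cW^{1/2+\delta+\sigma}+\cM^{1-2\delta+\sigma}$.
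\end{lemma}
\begin{proof}
Write $\rho=1-2\delta+\sigma$.

\emph{Step 1: the oscillatory part.} Denote it by $R$. Add the velocity $(-\ep\dot\Psi_z/r,\ \dot v^\theta,\ \mathrm D_r\dot\Psi/r)$ and the pressure $\dot\pi$, where
\[
\dot v^\theta=-\mathfrak d_t^{-1}R^\theta,\qquad\dot\Psi=-r\,\mathfrak d_r^{-1}\mathfrak d_t^{-1}R^z,\qquad\dot\pi=\mathfrak d_r^{-1}(2\Omega\dot v^\theta-R^r).
\]
By \eqref{inv} these are in $\cM^\rho$. The terms $\mathfrak d_t\dot v^\theta$, $\mathfrak d_t\dot v^z$ and $\mathrm D_r\dot\pi-2\Omega\dot v^\theta$ cancel $R$ modulo $\cM^{\rho+\delta}$. Every other term of the linearisation at $v^B$ carries a factor $\ep$ and loses at most $4\delta$. All these linear terms have zero mean in $Y$.

\emph{Step 2: the terms $\cA',\cB',\cC$.} For each node $a$, choose bumps $(\dot\Omega,\dot W)\in\cM^\rho$ in its window, independent of $Y$. We require the linearised changes of the increments of $(\Psi,J,p,\Pi,K)$ to be
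\[
\Big(0,\ \ 0,\ \ \int\phi_a\cC/r,\ \ -\int\phi_a(\cB'+y\cC/r),\ \ -\int\phi_a\cA'\Big),
\]
where the integrals are in $y$. This is possible by Lemma \ref{conduit}. Add the associated velocity and the pressure $\dot p=\int_0^y(2\Omega\dot\Omega-\phi_a\cC/r)$.

The pressure is supported in $U_a$, and it cancels $\phi_a\cC$. To leading order, $\phi_a\cA'$ and $\phi_a\cB'$ are replaced by
\[
\phi_a\cA'+W\dot\Gamma+\Gamma\dot W\qquad\text{and}\qquad\phi_a\cB'+2W\dot W+\dot p.
\]
Both have zero integral in $y$. For the second, use $\int\dot p=-\int y\dot p_y$. So we can regauge them away by their primitives, which are supported in $U_a$. Integration from the axis preserves the weight $\zeta$, since $\zeta$ is nondecreasing in $y$. The regauging and the remaining linear terms contribute only terms in $\cM^{\rho+1-2\delta}$ to \eqref{slow}.

In Steps 1 and 2, products with the mean corrections lie in $\cM^{\rho+3/4}$, and their divergences lie in $\cM^{\rho+3/4-2\delta}$. By \eqref{prod}, the interactions with the waves lie in $\cW^\rho$. Hence (I) and (II) still hold, and (III) now holds with $\sigma+\delta$.

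\emph{Step 3: the wave part.} For each label and harmonic, solve \eqref{ode} with zero data at $\vartheta=-L$, taking for $\mathbf f$ minus the corresponding coefficient of the residual. By Lemma \ref{pulse} the solution has the same order and weight as $\mathbf f$. Indeed, the propagator does not depend on $r,z,t,\xi_2$, and derivatives in $\vartheta$ are given by the equation. Add the realisation of the solution. By \eqref{prod}, (I) now holds with $\sigma+\delta$.

\emph{Step 4: the terms $\cA,\cB$.} On each piece solve
\[
2\alpha_+\dot\alpha_+\mathsf d_++2\alpha_-\dot\alpha_-\mathsf d_-=(\ep\zeta)^{-1}(\cA/r^2,\ \cB/r),
\]
with the current $\cA$ and $\cB$. Add the realisation of \eqref{primary} with $\dot\alpha_\gamma$ in place of $\alpha_\gamma$. It lies in $\cW^{1/2+\delta+\sigma}$ and comes from homogeneous solutions of \eqref{ode}, so the improvement of (I) is preserved. Its mean product with $w^0$ cancels $\cA$ and $\cB$ modulo $\cM^{1+2\delta+\sigma}$. Its products with itself and with the other wave corrections also lie in this class.

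In Steps 3 and 4 the $\theta$-mean of $v\otimes v$ changes by $\cM^{1+\delta+\sigma}$. So Step 3 preserves (II), as was needed in Step 4, and both steps preserve the improvement of (III).
\end{proof}

\subsection{Conclusion}
Iterate Lemma \ref{iterate}, and substitute the actual value of $Y$. In the original units, the derivatives of order $n$ of the $j$-th corrections, and of their potentials, are $O(\ep^{j\delta-C(n+1)})$. Here $C$ does not depend on $j$ or $n$.

Multiply the $j$-th potentials, swirl components and pressures by $\sum_{|a|=k_j}\chi_a$. If $k_j$ increases sufficiently fast, then for large $j$ and $n\le j$ the bound becomes $2^{-j}\ep^{j\delta/2-C(n+1)}$. The sum $(u,p)$ is locally finite outside $\Sigma=\{0\}\times\cT$, and $u$ is divergence free. Comparing it with the $j$-th approximation, for each $j$, shows that its residual $f$ is negligible.

Finally, cut off all potentials, the swirl and the pressure by $\sum_{|a|=k}\chi_a$, for one large $k$. Then $u$, $p$ and $f$ have compact support in $\mathcal O$, and nothing has changed near $\Sigma$. In $U_a$ the distance to $\Sigma$ is at least $c\tau^{2|a|}$. So all derivatives of $f$ vanish on $\Sigma$ faster than any power of the distance. Hence $f\in C_c^\infty(\mathcal O)$.

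It remains to pass through $\Sigma$. In a chart of generation $k$ we have
\[
|u|\lesssim(2/\tau)^k,\qquad|p|\lesssim(2/\tau)^{2k},\qquad|\nabla u|\prec(2/\tau^2)^k.
\]
For $p$ we sum the geometrically growing contributions of the earlier generations. The chart has duration $O(\tau^{2k})$ and spatial volume $O(2^k\tau^{3k})$, and there are $O(\tau^{-2sk})$ such charts. Therefore generation $k$ contributes $O((8\tau)^k)$ to $\|u(t)\|_{L^2}^2$, uniformly in $t$. Its contribution to $\iint|\nabla u|^2$ is $\prec(8\tau^{1-2s})^k$. By \eqref{tau}, $u\in C_tL^2_x\cap L^2_tH^1_x$. Similarly $p\in L^{3/2}$.

Let $\psi_k=\sum_{|a|=k}\chi_a$. The same estimates give
\[
\iint|u|^2\big(|\p_t\psi_k|+|\Delta\psi_k|\big)+\big(|u|^3+|p||u|\big)|\nabla\psi_k|\lesssim(16\tau^{1-2s})^k\to0.
\]
Outside $\Sigma$ the pair $(u,p)$ is a classical solution, so it satisfies \eqref{LEI} with equality. Multiplying test functions by $1-\psi_k$ and letting $k\to\infty$ extends this equality across $\Sigma$. The same argument, with smaller error terms, applies to \eqref{NS}. Since $u\in C_tL^2_x$, the global energy equality holds between any two times. Thus $(u,p)$ is a suitable weak solution.

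Each $t_0\in\cT$ belongs to a node of every generation $k$, and $|u(\cdot,t_0)|\asymp(2/\tau)^k$ in the window of that node. These windows shrink to the origin, so $(0,t_0)$ is a singular point. Outside $\Sigma$ the solution is smooth. \qed

\section{Proof of the core lemma (Lemma \ref{core})}\label{s7}
By \eqref{ABy}, the condition $\sT=\nu\sS$ means
\begin{equation}\label{coreeq}
\begin{split}
\nu(2y\Omega_{yy}+4\Omega_y)&=\Omega_t+W\Omega_z-y^{-1}\Psi_z(y\Omega)_y,\\
\nu(2yW_{yy}+2W_y)&=W_t+WW_z-\Psi_zW_y+p_z,\qquad p_y=\Omega^2.
\end{split}
\end{equation}
The axis values determine the Taylor series in $y$ uniquely. So solutions that are analytic in $y$ patch together, and the result is of finite type. In this section $x$ denotes a rescaling of $y$.

\emph{Step 1: a Banach algebra.} On a compact region of the $(z,t)$-plane, set
\[
|f|_R=\sum_\alpha\frac{R^{|\alpha|}}{(|\alpha|!)^{3/2}}\sup|\p^\alpha f|,\qquad\|f\|_n=\sup_{R_0/2\le R<R_0}(R_0-R)^{3n/2}|f|_R.
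\]
Here $R_0\le1$ is chosen so that the data have finite norm $|\cdot|_{R_0}$. The norms $|\cdot|_R$ are submultiplicative, and $|\p f|_{R'}\le C(R-R')^{-3/2}|f|_R$ for $R'<R$. Taking $R-R'=(R_0-R')/(n+2)$ gives
\[
\|fg\|_{n+n'}\le\|f\|_n\|g\|_{n'},\qquad\|\p f\|_{n+1}\le C(n+1)^{3/2}\|f\|_n.
\]
Let $\mathcal X$ be the algebra of series $\sum f_nx^n$ with $\sum6^n\|f_n\|_n<\infty$.

For $j=1,2$, the operator $2x\p_x^2+2j\p_x$ has the right inverse
\[
\mathcal I_j:\ x^n\mapsto\frac{x^{n+1}}{2(n+1)(n+j)}.
\]
In the coefficient of $x^n$, each term on the right of \eqref{coreeq} costs a factor of at most $C(n+1)^{3/2}$. For the terms with $\Psi_z$ the factor is $C(i+1)^{1/2}(n-i+1)$, where $0\le i\le n$. Hence, after applying $\mathcal I_j$, all these terms are bounded linear or bilinear maps on $\mathcal X$, with a factor $(n+1)^{-1/2}$ to spare.

\emph{Step 2: existence.} Put $y=\nu x/\Lambda'$, and use $\eta\Omega$ and $W$ as the unknowns. The right-hand sides acquire a factor $1/\Lambda'$. The parameters $\nu$ and $\eta$ enter only through a coefficient $\nu/\eta^2$ in the equation for $p$. For large $\Lambda'$, the contraction principle gives a solution in $\mathcal X$ that depends analytically on this coefficient near zero. This proves existence, and convergence as $\nu\to0$, for $\hat y\le cq$.

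On $\cZ_a(0.05)$ we need a larger radius. Put $y=\nu x/\Lambda$ and $\Omega=\tilde\Omega/\eta m$. By Lemma \ref{axis}(iii), the left-hand sides of the equations become
\[
2x\tilde\Omega_{xx}+4\tilde\Omega_x+\tilde\Omega\qquad\text{and}\qquad2xW_{xx}+2W_x.
\]
The right-hand sides are those of \eqref{coreeq}, written for $\tilde\Omega,W$ in the variable $x$ and divided by $\Lambda$. On the axis $\tilde\Omega=1$, $W=0$ and $p_z=\beta$. These data do not depend on $\Lambda$, and $p_x=O(\nu)$ for fixed $\Lambda$ and $\eta$.

The operator $1+\mathcal I_2$ is invertible on $\mathcal X$ by its Neumann series. So for large $\Lambda$, and then small $\nu$, there is a solution in $\mathcal X$. Its limit as $\nu\to0$ satisfies, in $\mathcal X$,
\[
m\Omega^*=\mathcal J(x)+O(1/\Lambda),\qquad W^*=O(1/\Lambda),\qquad\mathcal J(x)=\sum_{n\ge0}\frac{(-x/2)^n}{n!\,(n+1)!}.
\]
On $[0,4]$ we have $\mathcal J>0$ and $\mathcal J'<0$. Also $(x\mathcal J)'(4)=\sum(-2)^n/(n!)^2<0$.

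\emph{Step 3: the edge.} In node units let
\[
\hat y_e=4\chi/\Lambda+(1-\chi)c'q.
\]
Here $\chi$ is a fixed cutoff that equals $1$ on $\cZ'$ and is supported inside $\cZ''$, and $c'$ is chosen very small after $\Lambda$.

Outside $\cZ''$, as $c'\to0$ we have, uniformly in $\hat y$,
\[
A^*_{\hat y}=2\hat y\big(\alpha+o(1)\big),\qquad B^*_{\hat y}=\beta+o(1),
\]
where $\alpha=-(m_t+(wm)_z)/m^2<0$.

On $\cZ''$ the function $\Lambda\hat y_e$ is at most $4$, and its derivatives are bounded independently of $\Lambda$. Therefore
\[
A^*_{\hat y}=2\hat y\Omega^*\big(-\Lambda+O(1)\big),\qquad B^*_{\hat y}=\beta+O(1/\Lambda).
\]
Since $A^*=4\hat y^2\Omega^*_{\hat y}$ for $\hat y\le\hat y_e$, these formulae prove (a) and (c).

Over $\cZ'$ we have $\Lambda\hat y_e=4$. At the edge, $A^*+4\hat y\Omega^*=4\hat y(\hat y\Omega^*)_{\hat y}<0$. Beyond the edge, the $\hat y$-derivative of $A^*+4\hat y\Omega^*$ is $A^*_{\hat y}+4\Omega^*\le-\Lambda\hat y\Omega^*/2$. This proves (b).

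\emph{Step 4: the full equations.} In node units, the axisymmetric Navier--Stokes equations differ from \eqref{coreeq} in two ways. The left-hand sides also contain $\nu\ep^2\Omega_{zz}$ and $\nu\ep^2W_{zz}$. Moreover, with $U=-\Psi_z/2y$,
\[
p_y=\Omega^2-\ep^2\big(U_t+WU_z-\Psi_zU_y+U^2-\nu(2yU_{yy}+4U_y+\ep^2U_{zz})\big).
\]
We look for a formal solution $\uu^c+\sum_{j\ge1}\ep^{2j}\uu_j$, with a similar series for the pressure, whose corrections vanish on the axis. Each term solves the linearisation of \eqref{coreeq}, with a source built from finitely many derivatives of earlier terms.

Let $a_n$ be the $\|\cdot\|_{n+n_j}$ norm of the $n$-th Taylor coefficient of the $j$-th term, where $n_j$ is sufficiently large. By Step 1,
\[
a_{n+1}\le C_j(n+1)^{-1/2}\sum_{i\le n}b_ia_{n-i}+d_n.
\]
By induction on $j$, the series $\sum b_nx^n$ and $\sum d_nx^n$ converge for $x<6$. Since the prefactor tends to zero, $\sum a_nx^n$ also converges for $x<6$. Thus all terms are smooth and of finite type on the common region $y\le5y_e/4$.

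Multiply the $j$-th term by $\sum_{|a|=k_j}\chi_a(0,z,t)$, with $k_j$ increasing sufficiently fast, and sum over $j$. The result is $O(\ep^2)$ with all derivatives. Comparison with the partial sums shows that the residual of the corrected core is negligible. \qed

\end{document}
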